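\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{otherthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Fc}{\mathcal{F}^c}
\newcommand{\Ws}{W^{s}_{loc}}
\newcommand{\Wu}{W^{u}_{loc}}
\newcommand{\Wcs}{W^{cs}_{loc}}
\newcommand{\Wcu}{W^{cu}_{loc}}

\title[Uniform compactness of center foliations]{Uniform compactness of compact center foliations of partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
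Let $f$ be a partially hyperbolic $C^1$-diffeomorphism of a closed manifold which preserves a center foliation with compact leaves. We prove, in all dimensions, that the volume of the center leaves is bounded if $f$ is dynamically coherent. This answers the first part of a question of Pugh for coherent systems. Coherence need not be assumed if $f$ is transitive or volume preserving, or if one of the three invariant bundles is one-dimensional.\\
In particular, if the unstable bundle is one-dimensional and oriented, then compactness of the center leaves alone implies that the leaf space is a torus on which $f$ acts, up to conjugacy, as a hyperbolic automorphism.
\end{abstract}
\maketitle

\section{Introduction}

This article removes the hypothesis of bounded leaf volume from the classification of codimension one partially hyperbolic diffeomorphisms with compact center leaves, and shows that this hypothesis is automatic for coherent systems of any dimension. Let $M$ be a closed connected Riemannian manifold. A $C^1$-diffeomorphism $f:M\to M$ is \emph{partially hyperbolic} if there is a continuous $df$-invariant splitting into non-trivial bundles
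$$TM=E^s\oplus E^c\oplus E^u$$
such that $\|df(w^s)\|<\|df(w^c)\|<\|df(w^u)\|$ and $\|df(w^s)\|<1<\|df(w^u)\|$ for all $x\in M$ and all unit vectors $w^\alpha\in E^\alpha(x)$. Throughout, $\Fc$ is an $f$-invariant continuous foliation with $C^1$-leaves tangent to $E^c$, and it is \emph{compact}, that is, all its leaves are compact. It is \emph{uniformly compact} if the volumes of its leaves are bounded. We call $f$ \emph{dynamically coherent} if there are invariant foliations tangent to $E^s\oplus E^c$ and to $E^c\oplus E^u$ whose leaves are unions of leaves of $\Fc$. We call $f$ \emph{centrally transitive} if some center leaf has a dense forward orbit.

Sullivan \cite{S76} showed that a compact foliation of a closed manifold need not be uniformly compact. Pugh asked whether this can happen for a center foliation (see \cite[Problem 48]{RRU07} and \cite{G11,DM20}), and the conjecture that it cannot is recorded in \cite{BB16}. The structure theory of these systems depends on the answer: Bohnet's classification for $\dim E^u=1$ in \cite{B13} and the results of Bohnet and Bonatti in \cite{BB16} assume uniform compactness.

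There are two ways in which a leaf can become large while it passes close to an invariant family of leaves of bounded volume. It can drift along the family instead of following one of its leaves, or it can cover one of them with a large degree. We exclude the first by hyperbolicity. We exclude the second by showing that unbounded degrees would accumulate along a single pseudo orbit, which would then be shadowed by a non-compact leaf.

Our main result is the following.
\begin{thm}\label{t.main}
Let $f:M\to M$ be a partially hyperbolic $C^1$-diffeomorphism with an $f$-invariant compact center foliation $\Fc$. Then $\Fc$ is uniformly compact in each of the following cases:
\begin{enumerate}
\item $f$ is dynamically coherent, or every curve tangent to $E^c$ lies in a leaf of $\Fc$;
\item every point of $M$ is chain recurrent (for instance, $f$ is transitive or preserves a volume), or $f$ is centrally transitive;
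\item one of the bundles $E^s$, $E^c$, $E^u$ is one-dimensional.
\end{enumerate}
\end{thm}
The first two cases carry no restriction on dimensions, and the last two carry no coherence assumption. The third case gives the classification of \cite{B13} without its hypothesis on the volume.
\begin{thm}\label{t.torus}
Let $f:M\to M$ be a partially hyperbolic $C^1$-diffeomorphism with an $f$-invariant compact center foliation $\Fc$. If $E^u$ is one-dimensional and oriented, then $\Fc$ has trivial holonomy, $M/\Fc$ is homeomorphic to $\mathbb{T}^q$ with $q=\codim\Fc$, and the homeomorphism induced by $f$ is topologically conjugate to a hyperbolic automorphism of $\mathbb{T}^q$.
\end{thm}
Uniform compactness implies dynamical coherence by \cite{BB16}. Hence Theorem~\ref{t.main} also gives:
\begin{corol}
An invariant compact center foliation is uniformly compact if and only if $f$ is dynamically coherent. Both properties always hold if $\dim M\le5$.
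\end{corol}

We prove Theorem~\ref{t.main} in three steps:
\begin{enumerate}
\item \emph{Stability of volume bounds}: under a weak form of coherence, we control the leaves whose orbits stay close to an invariant set of bounded volume (Proposition~\ref{p.stability}).
\item \emph{Absence of bad sets}: we apply this to the last non-empty set in Epstein's hierarchy of bad sets, and find that the hierarchy is trivial (Theorem~\ref{t.criterion}).
\item \emph{Removing coherence}: weak coherence is automatic for circle leaves and on minimal repellers (Propositions~\ref{p.circle} and~\ref{p.minimal}). If $\dim E^u=1$, such a repeller is all of $M$ (Proposition~\ref{p.codim}).
\end{enumerate}

\begin{rem}[What remains open]
We do not prove the conjecture for arbitrary invariant compact center foliations. By Theorem~\ref{t.main}, a counterexample would be neither dynamically coherent nor chain recurrent, and its three bundles would all have dimension at least two. Pugh also asked whether a finite cover of $f$ fibers over an Anosov diffeomorphism. We obtain this only when $E^u$ or $E^s$ is one-dimensional.
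\end{rem}

\textbf{Related work:} the closest result is that of De Martino and Martinchich \cite{DM20}, who proved uniform compactness, and hence Theorem~\ref{t.torus}, for dynamically coherent $f$ with $\dim E^u=1$. Assuming unique integrability, Gogolev \cite{G11} treated center foliations of codimension two, and circle foliations with $\dim E^s,\dim E^u\le2$. For coherent $f$, Carrasco \cite{C15} used Epstein's hierarchy to reduce the problem to periodic leaves, and solved it under completeness or Lyapunov stability. His preprint \cite{C14} treats coherent circle foliations. Our use of a fixed point theorem for shadowing follows Kryzhevich and Tikhomirov \cite{KT13}. Lemma~\ref{l.return} is a variant of the coherence argument of \cite{BB16}. Section~\ref{s.codim} adapts the argument of Newhouse \cite{N70} and Hiraide \cite{H01}, as was done in \cite{B13,DM20}; in our situation no center stable foliation is available outside the repeller.

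\textbf{Plan of the article:} Section~\ref{s.background} contains the local tools. The first two steps are carried out in Sections~\ref{s.stability} and~\ref{s.uniform}. Section~\ref{s.coherence} verifies weak coherence, and Section~\ref{s.codim} deals with a one-dimensional unstable bundle and completes the proofs.

\section{Background}\label{s.background}

\subsection{Compact foliations.}
We write $L(x)$ for the center leaf through $x$, and
$$v(x)=\vol L(x),\qquad \pi(x)=\pi_1(L(x),x).$$
A set is \emph{saturated} if it is a union of center leaves. A \emph{center path} is a piecewise $C^1$ path $[0,1]\to M$ inside a center leaf. Two paths $\gamma,\sigma$ are \emph{$\kappa$-close} if $d(\gamma(t),\sigma(t))\le\kappa$ for all $t$.

The function $v$ is lower semicontinuous \cite{E76}, and the ratios $v(f^{\pm1}x)/v(x)$ are bounded. Center balls of a fixed small radius have volumes bounded from above and away from zero. So a bound on the volume of a leaf also bounds its diameter, and the cardinality of any subset whose points are a definite distance apart in the leaf. The group $\pi(x)$ is finitely generated, so it has finitely many subgroups of each index. In particular, any family of its subgroups of bounded index has an intersection of finite index.

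For a compact saturated set $Z$, the \emph{bad set} $B(Z)$ consists of the points of $Z$ at which $v|_Z$ is not locally bounded (cf.\ \cite{E72,EMS77}). It is compact and saturated, it is invariant if $Z$ is, and it is nowhere dense in $Z$ by Baire's theorem.

\subsection{Local structure.}
Fix $\lambda<1$ strictly larger than the norms of $df|_{E^s}$ and $df^{-1}|_{E^u}$, and fix a small $\rho>0$. Let $P(x)$, $\Ws(x)$, $\Wu(x)$ be the open balls of radius $\rho$ around $x$ in its center leaf, its stable leaf $W^s(x)$ and its unstable leaf $W^u(x)$. We call $P(x)$ the \emph{plaque} of $x$. The sets
$$\Wcs(x)=\bigcup_{y\in P(x)}\Ws(y),\qquad \Wcu(x)=\bigcup_{y\in P(x)}\Wu(y)$$
are $C^1$-disks tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$. This does not require coherence; see \cite[Theorem 6.1]{HPS77} and \cite[Section 3]{G11}. If $d(x,y)$ is much smaller than $\rho$, then $\Wcs(x)\cap\Wu(y)$ is a single point. It depends continuously on $(x,y)$, and the center, stable and unstable arcs joining it to $x$ and $y$ have length $O(d(x,y))$. The same holds for $\Wcu(x)\cap\Ws(y)$.

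We shall work at a scale $r$, fixed in Subsection~\ref{ss.shadows}. The constants in $O(\cdot)$ depend only on $f$ and on the choices made in this subsection, and not on $r$. We take $r$ so small that each of the finitely many quantities $O(r)$ below is much smaller than $\rho$. Two points are \emph{near} each other if their distance is $O(r)$. For such points the relations $y\in P(x)$, $y\in\Wcs(x)$ and $y\in\Wcu(x)$ are preserved by $f^{\pm1}$, and the last two together imply the first. By connectedness, $O(r)$-close center paths $\gamma,\sigma$ satisfy
\begin{equation}\label{e.plaque}
\sigma(0)\in P(\gamma(0))\quad\Longrightarrow\quad\sigma(t)\in P(\gamma(t))\ \text{ for all }t.
\end{equation}

As in \cite[Section 2]{BB16}, we fix a smooth complement of $E^c$ and let $D(x)$ be the exponential image of a small ball in its fiber at $x$. The plaque of a point near $x$ meets $D(x)$ exactly once, and the disks $D(x')$, $x'\in P(x)$, are pairwise disjoint. Let $\gamma$ be a center path starting at $x$ and let $y$ be near $x$. The \emph{lift of $\gamma$ to $y$} is the center path $\sigma$ with $\sigma(0)=P(y)\cap D(x)$ and $\sigma(t)\in D(\gamma(t))$. As long as it stays near $\gamma$, it can be continued uniquely and depends continuously on $y$.

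A center leaf $L$ meets each disk $D(x)$ and each local stable leaf in $O(\vol L)$ points. Likewise, a given point lies in $D(x)$ for at most $O(\vol L)$ points $x\in L$. Any finite subset of a stable leaf is eventually mapped into a local stable leaf. Hence, as observed in \cite{G11},
\begin{equation}\label{e.count}
\sup_{n\ge0}\vol(f^nL)\le C\quad\Longrightarrow\quad \#\big(L\cap W^s(x)\big)=O(C)\ \text{ for all }x.
\end{equation}

\subsection{Parallel leaves.}
\begin{defn}
The pair $(x,y)$ is \emph{$\kappa$-parallel} if every center path starting at $x$ is $\kappa$-close to a center path starting at $y$.
\end{defn}
If $(x,y)$ is $\kappa$-parallel and $(y,z)$ is $\kappa'$-parallel, then $(x,z)$ is $(\kappa+\kappa')$-parallel. If $\gamma$ is $\kappa$-close to a center path $\sigma$ starting at $y$, with $\kappa=O(r)$, then the lift of $\gamma$ to $y$ is $t\mapsto P(\sigma(t))\cap D(\gamma(t))$, and it is $O(\kappa)$-close to $\gamma$. The next lemma is a form of the stability results of \cite{E76}.

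\begin{lemma}\label{l.epstein}
For all $C,\kappa>0$ there is $\delta>0$ such that $(x,y)$ is $\kappa$-parallel whenever $v(x),v(y)\le C$ and $d(x,y)<\delta$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l.epstein}]
Let $\ell$ bound the diameter of $L(x)$ and let $N$ bound $\#(L(y)\cap D(x))$; both depend only on $C$. Call a center loop at $x$ short if its length is at most $2\ell+1$. For small $\delta$, every center path from $x$ of length at most $N(2\ell+1)$ has a lift to $y$ which is $\kappa/2$-close to it. For $k\le N$ let $J_k\subset L(y)\cap D(x)$ be the set of end points of the lifts of products of at most $k$ short loops. These sets increase, so $J_k=J_{k+1}$ for some $k<N$. Thus each short loop lifts from each point of $J_k$ to a $\kappa/2$-close path ending in $J_k$. Consequently every product of short loops has a $\kappa/2$-close lift.

Cut an arbitrary center path from $x$ into arcs of length at most one, and join their end points to $x$ by paths of length at most $\ell$. This gives a product of short loops whose lift contains the lift of the given path. Finally, modify this lift close to $t=0$ so that it starts at $y$.
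\end{proof}

\begin{lemma}\label{l.cover}
Let $(x,y)$ be $\kappa$-parallel, with $\kappa=O(r)$. Then $(y,x)$ is $O(\kappa)$-parallel, and every point of $L(y)$ is the end point of the lift to $y$ of a center path from $x$. Moreover, there is an isomorphism $\phi_{x,y}$ from a subgroup of $\pi(x)$ onto a subgroup of $\pi(y)$ with the following properties:
\begin{enumerate}
\item Its domain consists of the classes of loops whose lift to $y$ is closed. The domain has index $O(v(y))$ and the image has index $O(v(x))$.
\item $v(y)=O\big([\pi(x):\dom\phi_{x,y}]\,v(x)\big)$.
\item If $\phi_{x,y}(g)=h$, then every loop representing one of $g,h$ is $O(\kappa)$-close to a loop representing the other. Conversely, if $g\in\pi(x)$ and $h\in\pi(y)$ have $O(r)$-close representatives, then $\phi_{x,y}(g)=h$.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l.cover}]
The pairs $(a,b)\in L(x)\times L(y)$ with $b$ in the interior of $D(a)$ form a $C^1$-manifold. Its two projections are local diffeomorphisms. Let $Q$ be the component of $(x,P(y)\cap D(x))$. It consists of the pairs $(\gamma(1),\sigma(1))$, where $\gamma$ starts at $x$ and $\sigma$ is its lift to $y$. Hence $d(a,b)=O(\kappa)$ on $Q$. Since both leaves are compact, so is $Q$, and the projections $\alpha:Q\to L(x)$ and $\beta:Q\to L(y)$ are finite coverings. Lifting paths through $\beta$ gives the first two assertions.

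Put $\phi_{x,y}=\beta_*\alpha_*^{-1}$, moving the base point to $y$ inside $P(y)$. The degrees of $\alpha$ and $\beta$ are $O(v(y))$ and $O(v(x))$ by the counts preceding \eqref{e.count}, which proves (1). The local maps $\beta\alpha^{-1}$ have bounded derivative, which proves (2). The first part of (3) follows by lifting loops to $Q$. For the second part, if $\gamma,\sigma$ are $O(r)$-close loops at $x,y$, then the lift $t\mapsto P(\sigma(t))\cap D(\gamma(t))$ is closed and is homotopic to $\sigma$ along plaques.
\end{proof}

\subsection{Weak coherence.}
A point $x$, or its center leaf, is \emph{tame} if $\sup_{n\in\mathbb Z}v(f^nx)<\infty$. A \emph{$cs$-set} is a non-empty compact invariant set which is a union of center leaves and a union of stable leaves. The main example is $M$. If $X$ is a $cs$-set and $x,y\in X$ are near each other, then both $\Wcs(x)\cap\Wu(y)$ and $\Wcu(x)\cap\Ws(y)$ lie in $X$.

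\begin{defn}
We say that $f$ is \emph{weakly coherent} on the $cs$-set $X$ if the following holds for every tame $x\in X$. Each $y\in X\cap\Ws(x)$ has a neighborhood in $L(y)$ contained in $\Wcs(x)$, and each $y\in X\cap\Wu(x)$ has a neighborhood in $L(y)$ contained in $\Wcu(x)$.
\end{defn}
It suffices to check this when the stable or unstable distance from $x$ to $y$ is at most $r/2$. Indeed, for $y\in\Ws(x)$ and $n>0$, the map $f^n$ sends a neighborhood of $y$ in $\Wcs(x)$ onto a neighborhood of $f^ny$ in $\Wcs(f^nx)$.

In the next two lemmata $f$ is weakly coherent on $X$. Both have symmetric versions, with the same proofs, in which $s$ and $u$ are exchanged and $f$ is replaced by $f^{-1}$.

\begin{lemma}\label{l.persist}
Let $\gamma,\sigma$ be $O(r)$-close center paths in $X$ starting at $x,y$. Suppose that $x$ is tame and $y\in\Wcs(x)$. Then $\sigma(t)\in\Wcs(\gamma(t))$ for all $t$. Moreover, $\Wcs(x)$ and $\Wcs(y)$ coincide near $x$.
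\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l.persist}]
The set of such $t$ is closed, because the connecting center and stable arcs have length $O(r)$. It is open by weak coherence. Taking $\gamma$ constant, we see that the points of $P(y)$ near $y$ lie in $\Wcs(x)$. Hence so do the points of $\Wcs(y)$ near $y$. In exponential coordinates both disks are graphs over $E^s(x)\oplus E^c(x)$, so they coincide near $x$.
\end{proof}

\begin{lemma}\label{l.forward}
Let $L\subset X$ be a center leaf, each of whose points lies in $\Ws(z)$ for some tame $z\in X$. Then $\sup_{n\ge0}\vol(f^nL)<\infty$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l.forward}]
By weak coherence and compactness, $L$ is covered by finitely many open sets $V_i\subset L\cap\Wcs(z_i)$ with $z_i\in X$ tame. We take them so small that the projections $V_i\to P(z_i)$ along stable disks are injective. Put $\Lambda=\bigcup_iL(z_i)$. By \eqref{e.count}, $\Lambda$ meets each stable leaf in a bounded number of points. Hence there is $N$ such that $L$, and therefore every $f^nL$, meets each stable leaf in at most $N$ points.

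Choose sets $J_n\subset f^n\Lambda$ of bounded cardinality which are $r$-dense for the metric of the leaves. For large $n$, every $y\in f^nL$ is at stable distance at most $r$ from $f^n\Lambda$. So $y\in\Wcs(e)$ for some $e\in J_n$ near $y$. By Lemma~\ref{l.persist} the point $\Ws(e)\cap\Wcu(y)$ belongs to $\Wcs(y)$, hence to $P(y)$. Thus $f^nL$ is covered by the plaques of its intersection points with the leaves $W^s(e)$, $e\in J_n$. There are at most $N\cdot\#J_n$ of these.
\end{proof}

\section{Stability of volume bounds}\label{s.stability}

In this section and the next, $X$ is a $cs$-set on which $f$ is weakly coherent. A \emph{set of bounded volume} is a non-empty compact invariant saturated subset of $X$ on which $v$ is bounded. We prove:

\begin{prop}\label{p.stability}
For every set $Y$ of bounded volume there are $\delta,K>0$ with the following properties for all $x\in X$:
\begin{enumerate}
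\item If $d(f^nx,Y)<\delta$ for all $n\in\mathbb Z$, then $v(x)\le K$.
\item Suppose that $d(f^nx,Y)<\delta$ for $a\le n\le b$, and that $(y,f^ax)$ and $(y',f^bx)$ are $\delta$-parallel for some $y,y'\in Y$. Then $v(f^mx)\le Kv(f^nx)$ for all $m,n\in[a,b]$.
\end{enumerate}
\end{prop}

\subsection{Shadows.}\label{ss.shadows}
For $y\in D(p)$ let $y^s,y^u$ be the components of $\exp_p^{-1}y$ in $E^s(p)$ and $E^u(p)$. They are coordinates on $D(p)$. Put $D_t(p)=\{y\in D(p):|y^s|,|y^u|\le t\}$. If $d(fp,p')\le\epsilon\le r$, then the map
$$T:D_r(p)\to D(p'),\qquad T(y)=P(fy)\cap D(p'),$$
is continuous and injective. Since $f$ is $C^1$ and the splitting is continuous,
\begin{equation}\label{e.linear}
T(y)^s=A^sy^s+e^s(y),\qquad T(y)^u=A^uy^u+e^u(y).
\end{equation}
Here $A^s,A^u$ are linear, $\|A^s\|,\|(A^u)^{-1}\|\le\lambda$, and $|e^s|,|e^u|=o(r)+O(\epsilon)$ uniformly in $p,p'$. Inside $D_r(p)$ the disks $\Wcs(p)$ and $\Wcu(p)$ are graphs $y^u=\xi^u(y^s)$ and $y^s=\xi^s(y^u)$ of continuous maps of size $o(r)$.

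We now fix $r$, and then $\epsilon$, such that
$$|e^s|,\ |e^u|,\ |\xi^s|,\ |\xi^u|\le(1-\lambda)r/2 .$$
We then fix $0<\eta<\epsilon$ so small that, for $\eta$-parallel pairs, the terms $O(\eta)$ in Lemma~\ref{l.cover} are at most $\epsilon$ and the lift of any center path $\gamma$ stays in $D_{r/2}(\gamma(t))$.

Let $(p_n)_{n\in I}$ be an $\epsilon$-pseudo orbit, that is, $I\subset\mathbb Z$ is an interval and $d(fp_n,p_{n+1})\le\epsilon$. A \emph{shadow} of it is a sequence $x_n\in D_r(p_n)$ with $x_{n+1}\in P(fx_n)$. A shadow is determined by any one of its terms. If $I=[a,b]$, we call the shadow \emph{anchored} if $x_a\in\Wcu(p_a)$ and $x_b\in\Wcs(p_b)$. An anchored shadow lies in $X$ if $p_b\in X$.

\begin{lemma}\label{l.shadow}
Every $\epsilon$-pseudo orbit $(p_n)_{a\le n\le b}$ has an anchored shadow. Every shadow with $|x_a^s|,|x_b^u|\le r/2$, in particular every anchored one, satisfies $x_n\in D_{r/2}(p_n)$ for all $n$.
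\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l.shadow}]
Use \eqref{e.linear} for each pair $(p_n,p_{n+1})$ and define $(x_n)\mapsto(\bar x_n)$ by
\begin{align*}
\bar x^s_a&=\xi^s(x_a^u),&\bar x^s_{n+1}&=A_n^sx_n^s+e_n^s(x_n),\\
\bar x^u_b&=\xi^u(x_b^s),&\bar x^u_n&=(A_n^u)^{-1}\big(x_{n+1}^u-e_n^u(x_n)\big).
\end{align*}
This is a continuous map of $\prod_nD_r(p_n)$ into itself. By Brouwer's theorem it has a fixed point, which is an anchored shadow. Any shadow satisfies
$$|x_{n+1}^s|\le\lambda|x_n^s|+(1-\lambda)r/2,\qquad |x_n^u|\le\lambda|x_{n+1}^u|+(1-\lambda)r/2,$$
and the second assertion follows by induction from the two ends.
\end{proof}

From now on we fix a set $Y$ of bounded volume. A \emph{chain} is a sequence $p=(p_n)_{n\in I}$ in $Y$ such that all pairs $(fp_n,p_{n+1})$ are $\eta$-parallel. A shadow of $p$ is \emph{parallel at $n$} if every center path $\gamma$ starting at $p_n$ has a lift to $x_n$ which stays in $D_{r/2}(\gamma(t))$. It is \emph{parallel} if this holds at every $n$.

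\begin{lemma}\label{l.parallel}
Suppose that a shadow of a chain $(p_n)_{a\le n\le b}$ is anchored, or that it is parallel at $a$ and at $b$. Then it is parallel.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l.parallel}]
Let $\gamma_m$ be a center path starting at $p_m$. By the choice of $\eta$ we can complete it, forwards and backwards, to a family of center paths $\gamma_n$ starting at $p_n$ such that $\gamma_{n+1}$ is $\epsilon$-close to $f\gamma_n$. Let $\sigma_n$ be the lift of $\gamma_n$ to $x_n$. Let $t_0\le1$ be maximal such that $\sigma_n(t)$ is defined and lies in $D_r(\gamma_n(t))$ for all $n$ and all $t\le t_0$.

By \eqref{e.plaque}, $(\sigma_n(t_0))$ is a shadow of the $\epsilon$-pseudo orbit $(\gamma_n(t_0))$. In the first case it is anchored, by Lemma~\ref{l.persist}. In the second case its two ends lie in the disks of size $r/2$ by hypothesis. In both cases Lemma~\ref{l.shadow} gives $\sigma_n(t_0)\in D_{r/2}(\gamma_n(t_0))$ for all $n$. There are finitely many indices, so $t_0=1$. The same estimate applies at every $t\le t_0$.
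\end{proof}

\subsection{Chains and fundamental groups.}
To a chain $p$ we attach the isomorphisms
$$\psi_n=\phi_{fp_n,p_{n+1}}\circ f_*$$
between subgroups of finite index of $\pi(p_n)$ and $\pi(p_{n+1})$. Let $\Gamma(p)$ be the group of sequences $(g_n)_{n\in I}$ with $g_n\in\pi(p_n)$ and $g_{n+1}=\psi_n(g_n)$. It projects isomorphically onto a subgroup $\Gamma_m(p)$ of each $\pi(p_m)$. This subgroup consists of the loops which remain closed when they are carried along the whole chain. In the next lemma it is essential that all leaves of $\Fc$ are compact, and not only those in $Y$.

\begin{lemma}\label{l.finite}
For every chain $p$, finite or infinite, $\Gamma_m(p)$ has finite index in $\pi(p_m)$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l.finite}]
By Lemmata~\ref{l.shadow} and~\ref{l.parallel}, each finite part of $p$ has a parallel shadow. Lifts depend continuously on their starting points, so a diagonal argument gives a parallel shadow $(x_n)_{n\in I}$ of $p$. Put $\chi_n=\phi_{p_n,x_n}$.

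The map $f$, followed by a change of base point inside a plaque, gives an isomorphism $\pi(x_n)\to\pi(x_{n+1})$. We use these to identify all $\pi(x_n)$ with one finitely generated group. The images of the $\chi_n$ have index $O(\sup_Yv)$ in it, so their intersection $H$ has finite index.

For $h\in H$ put $g_n=\chi_n^{-1}(h)$. If the loop $\sigma$ represents $h$ at $x_n$, then $h$ is represented at $x_{n+1}$ by a loop $O(r)$-close to $f\sigma$. By Lemma~\ref{l.cover}(3), both $f_*g_n$ and $g_{n+1}$ have representatives $O(r)$-close to $f\sigma$, and therefore $g_{n+1}=\psi_n(g_n)$. Thus $\Gamma_m(p)$ contains $\chi_m^{-1}(H)$, which has finite index.
\end{proof}

\begin{lemma}\label{l.index}
Let $\Sigma\subset Y$ be finite. Then $[\pi(p_m):\Gamma_m(p)]$ is bounded over all finite chains $p$ with values in $\Sigma$ and all $m$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l.index}]
Chains in $\Sigma$ are the paths of a finite directed graph with vertex set $\Sigma$. For a finite path $w$ let $\psi_w$ be the composition of the partial isomorphisms along $w$. Its domain and image have finite index. Let $i(w)$ be the index of its domain. If $ww'$ denotes $w$ followed by $w'$, then $\dom\psi_{ww'}=\psi_w^{-1}(\im\psi_w\cap\dom\psi_{w'})$, whence
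\begin{equation}\label{e.submult}
i(ww')\le i(w)\,i(w').
\end{equation}

Consider first only the paths inside one strongly connected component of the graph. There is a path $w$ such that $\dom\psi_{ww'}=\dom\psi_w$ for all continuations $w'$. Otherwise we could extend a path forever while decreasing the domain infinitely often, and the resulting infinite chain would contradict Lemma~\ref{l.finite}. Every extension of $w$ has the same property. So for each vertex $e$ of the component there is such a path $w_e$ ending at $e$. Then
$$\im\psi_{w_e}\subset\dom\psi_{w'}$$
for every path $w'$ in the component which starts at $e$. Hence $i$ is bounded on the paths of this component.

An arbitrary path consists of at most $\#\Sigma$ paths inside components and at most $\#\Sigma$ further edges. By \eqref{e.submult}, $i$ is bounded on all paths. The same argument with the arrows reversed bounds the index of $\im\psi_w$. Finally, $\Gamma_m(p)=\im\psi_w\cap\dom\psi_{w'}$, where $w$ and $w'$ are the parts of $p$ before and after $m$.
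\end{proof}

\subsection{Proof of Proposition~\ref{p.stability}.}
By Lemma~\ref{l.epstein} we can choose $\delta$ so small that the distances $O(\delta)$ below are at most $\eta/2$, and that any two points of $Y$ at such a distance are $\eta/2$-parallel. Let $\Sigma\subset Y$ be finite and $\delta$-dense. Given $x$ as in (1) or (2), choose $p_n\in\Sigma$ with $d(f^nx,p_n)<2\delta$. Then $d(fp_n,p_{n+1})=O(\delta)$, so $(p_n)$ is a chain.

Let $p$ be a finite part of this chain and let $(x_n)$ be a parallel shadow of $p$. For $g\in\Gamma(p)$ choose loops $\gamma_n$ representing $g_n$ such that $\gamma_{n+1}$ is $\epsilon$-close to $f\gamma_n$. Let $x_n^g$ be the end point of the lift of $\gamma_n$ to $x_n$. By \eqref{e.plaque}, $(x_n^g)$ is again a shadow of $p$. So if $x_n^g=x_n$ for one $n$, then this holds for all $n$. In other words, the subgroup
$$\Gamma'=\{g\in\Gamma(p):\ g_n\in\dom\phi_{p_n,x_n}\}$$
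does not depend on $n$. Lemmata~\ref{l.cover} and~\ref{l.index} give a constant $K_0$, depending only on $Y$ and $\Sigma$, such that for all $m,n$
\begin{equation}\label{e.volume}
v(x_m)\le K_0\,[\Gamma(p):\Gamma'],\qquad [\Gamma(p):\Gamma']\le K_0\,v(x_n).
\end{equation}

\begin{proof}[Proof of (2)]
The points $x_n=P(f^nx)\cap D(p_n)$ form a shadow of $(p_n)_{a\le n\le b}$. The pair $(p_a,y)$ is $\eta/2$-parallel, so $(p_a,f^ax)$ is $\eta$-parallel. Hence the shadow is parallel at $a$, and likewise at $b$. It is parallel by Lemma~\ref{l.parallel}, and \eqref{e.volume} gives $v(f^mx)\le K_0^2\,v(f^nx)$.
\end{proof}

\begin{proof}[Proof of (1)]
For $N>0$ define successively
$$z'=\Wu(f^Nx)\cap\Wcs(p_N),\qquad z''=\Ws(f^{-2N}z')\cap\Wcu(p_{-N}),\qquad z_N=f^Nz''.$$
These points lie in $X$. We have $d(f^nz_N,f^nx)=O(\lambda^{N-|n|}\delta)$ for $|n|\le N$, so $z_N\to x$. Furthermore $f^{-N}z_N\in\Wcu(p_{-N})$ and $f^Nz_N\in\Wcs(p_N)$. By Lemma~\ref{l.persist}, the points $x_n=P(f^nz_N)\cap D(p_n)$ form an anchored shadow of $p=(p_n)_{|n|\le N}$. It is parallel by Lemma~\ref{l.parallel}. We claim that $\Gamma'=\Gamma(p)$.

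Every point of $L(x_N)$ is the end point of the lift of a center path from $p_N$. By Lemma~\ref{l.persist} it lies on the local stable leaf of a point of $L(p_N)$. So the forward iterates of $L(x_N)$ have bounded volume, by Lemma~\ref{l.forward}. Symmetrically, so do the backward iterates of $L(x_{-N})$. Hence all $x_n$ are tame.

Let $g\in\Gamma(p)$. By Lemma~\ref{l.persist}, $x_N^g$ lies in $\Wcs(p_N)$ and therefore in $\Wcs(x_N)$. If $x_{n+1}^g\in\Wcs(x_{n+1})$, the same lemma lets us move both points inside their plaques and gives $fx_n^g\in\Wcs(fx_n)$. Thus $x_n^g\in\Wcs(x_n)$, and by induction this holds for all $n$. Starting from $-N$ we obtain $x_n^g\in\Wcu(x_n)$ in the same way. Hence $x_n^g\in P(x_n)\cap D(p_n)=\{x_n\}$, which proves the claim.

Now \eqref{e.volume} gives $v(z_N)=v(x_0)\le K_0$. By lower semicontinuity $v(x)\le K_0$.
\end{proof}

\section{Uniform compactness}\label{s.uniform}

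The following criterion underlies all cases of Theorem~\ref{t.main}.
\begin{thm}\label{t.criterion}
If $f$ is weakly coherent on the $cs$-set $X$, then $v$ is bounded on $X$.
\end{thm}
It follows from the fact that the volume cannot blow up only in a small neighborhood of a set of bounded volume:
\begin{prop}\label{p.isolate}
Every set $Y$ of bounded volume has an open neighborhood $U$ with the following property. If $Z\subset X$ is compact, invariant and saturated, and $v$ is bounded on $Z\setminus U$, then $v$ is bounded on $Z$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t.criterion}]
Define $X_0=X$ and $X_{\alpha+1}=B(X_\alpha)$, and take intersections at limit ordinals. These sets are compact, invariant and saturated, and they decrease strictly until they become empty. By compactness this cannot happen first at a limit ordinal. So there is a last non-empty set $Y=X_\alpha$. Since $B(Y)=\emptyset$, it is a set of bounded volume. Let $U$ be given by Proposition~\ref{p.isolate}.

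Suppose that $\alpha>0$. Then there is $\beta<\alpha$ with $X_{\beta+1}\subset U$: take the predecessor of $\alpha$ if there is one, and use compactness otherwise. The function $v|_{X_\beta}$ is locally bounded at each point of the compact set $X_\beta\setminus U$, so it is bounded there. By Proposition~\ref{p.isolate} it is bounded on $X_\beta$. Hence $X_{\beta+1}$ is empty, although it contains $Y$. This contradiction shows that $Y=X$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.isolate}.}
Let $\delta,K$ be given by Proposition~\ref{p.stability} for $Y$, and let $U$ be the open $\delta/2$-neighborhood of $Y$. By lower semicontinuity,
$$Y_1=\{x\in X:\ v(f^nx)\le K\text{ for all }n\in\mathbb Z\}$$
is a set of bounded volume. It contains every point of $X$ whose orbit stays in $\overline U$. By compactness, for each $\kappa>0$ there is $m(\kappa)$ such that
\begin{equation}\label{e.middle}
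x\in X,\quad f^nx\in\overline U\ \text{ for }|n|<m(\kappa)\qquad\Longrightarrow\qquad d(x,Y_1)<\kappa.
\end{equation}
Let $\delta_1,K_1$ be given by Proposition~\ref{p.stability} for $Y_1$.

\begin{lemma}\label{l.half}
Let $y\in X$ satisfy $f^nL(y)\subset\overline U$ for all $n\ge1$. Then for every large $m$ there is $q\in Y_1$ such that $(q,f^my)$ is $\delta_1/2$-parallel. The same holds with $f^{-1}$ in place of $f$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l.half}]
By \eqref{e.middle}, the distance to $Y_1$ tends to zero uniformly on $f^nL(y)$. Fix a large $k$. For $w\in f^kL(y)$ let $q\in Y_1$ be a closest point, and put $z=\Ws(w)\cap\Wcu(q)\in X$. The forward orbit of $z$ stays within $O(d(w,q))$ of that of $w$. Its backward orbit stays within $O(d(w,q))$ of that of a point of $L(q)\subset Y_1$. So, if $k$ is large enough, the whole orbit of $z$ is at distance less than $\delta_1$ from $Y_1$. Then $z$ is tame by Proposition~\ref{p.stability}(1).

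Lemma~\ref{l.forward} now applies to $f^kL(y)$ and shows that $v(f^my)$ is bounded for $m\ge0$. Since $d(f^my,Y_1)\to0$, Lemma~\ref{l.epstein} gives the conclusion. The proof for $f^{-1}$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.isolate}]
Let $C$ bound $v$ on $Z\setminus U$. Then every leaf in $Z$ of volume greater than $C$ is entirely contained in $U$. Suppose that $x_k\in Z$ and $v(x_k)\to\infty$. Let $(a_k,b_k)$ be the maximal interval of integers around $0$ on which $v(f^nx_k)>C$; its ends may be infinite. One iteration changes $v$ by a bounded factor, so $a_k\to-\infty$ and $b_k\to\infty$. By Proposition~\ref{p.stability}(1), the ends are not both infinite once $v(x_k)>K$. We pass to a subsequence along which all $a_k$ are finite; the case where all $b_k$ are finite is symmetric. Call a point $x$ \emph{good} if $(q,x)$ is $\delta_1$-parallel for some $q\in Y_1$.

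We may assume that $f^{a_k}x_k$ converges to a point $y$. For $n\ge1$, every point of $f^nL(y)$ is a limit of points of $f^{a_k+n}L(x_k)$, so $f^nL(y)\subset\overline U$. Fix $m\ge m(\delta_1)$ for which the conclusion of Lemma~\ref{l.half} holds, and put $a_k'=a_k+m$. Since $v(f^{a_k}x_k)\le C$ and $m$ is fixed, the sequence $v(f^{a'_k}x_k)$ is bounded. Moreover $f^{a_k'}x_k\to f^my$. By Lemma~\ref{l.epstein}, the pair $(f^my,f^{a_k'}x_k)$ is $\delta_1/2$-parallel for large $k$. Hence $f^{a_k'}x_k$ is good.

After passing to a further subsequence, the $b_k$ are all finite or all infinite. In the first case the same argument for $f^{-1}$ gives a fixed $m'\ge m(\delta_1)$ such that $f^{b_k'}x_k$ is good for $b_k'=b_k-m'$ and large $k$. In the second case Lemma~\ref{l.half}, applied to $x_k$ itself, gives $b_k'>0$ such that $f^{b_k'}x_k$ is good.

For large $k$ we have $a_k'<0<b_k'$, and \eqref{e.middle} gives $d(f^nx_k,Y_1)<\delta_1$ for $a_k'\le n\le b_k'$. Proposition~\ref{p.stability}(2) yields $v(x_k)\le K_1v(f^{a_k'}x_k)$. The right hand side is bounded, which is a contradiction.
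\end{proof}

\section{Sufficient conditions for weak coherence}\label{s.coherence}

\subsection{Coherent diffeomorphisms.}
\begin{proof}[Proof of Theorem~\ref{t.main}(1)]
If $f$ is dynamically coherent, then the center stable leaves are unions of center leaves and also of stable leaves (see \cite{BW08}). So $\Wcs(x)$ is an open subset of a center stable leaf, and with each point $y$ it contains a neighborhood of $y$ in $L(y)$.

Suppose instead that every curve tangent to $E^c$ lies in a center leaf, and let $y\in\Ws(x)$. Close to $y$, the transverse intersection $\Wcs(x)\cap\Wcu(y)$ is a $C^1$-manifold with tangent bundle $E^c$. Hence it is a neighborhood of $y$ in $L(y)$.

The unstable direction is symmetric. In both cases $f$ is weakly coherent on $M$, and Theorem~\ref{t.criterion} applies.
\end{proof}

\subsection{Circle leaves.}
In the absence of coherence we use the following lemma and its symmetric version for $f^{-1}$.
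\begin{lemma}\label{l.return}
Let $x,y$ be at stable distance at most $r$, and let $\sigma$ be a center path of length at most $r$ starting at $y$. Suppose that, for infinitely many $n>0$, the path $f^n\sigma$ is $r$-close to a center path starting at $f^nx$. Then $\sigma$ is contained in $\Wcs(x)$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l.return}]
For such an $n$ let $\gamma$ be the center path starting at $f^nx$, and put
$$w(t)=f^{-n}\big(\Wu(f^n\sigma(t))\cap\Wcs(\gamma(t))\big).$$
Then $w(0)=y$ and $d(w(t),\sigma(t))=O(\lambda^nr)$. Regard the disjoint union of the leaves $W^s(z)$, $z\in L(x)$, as a manifold which fibers over $L(x)$ and is immersed in $M$. By construction $w$ is a continuous path in this manifold, and it starts in the open subset $\Wcs(x)$. It stays near $x$, so it cannot reach the boundary of this disk. Hence $w$ lies in a compact part of $\Wcs(x)$ which does not depend on $n$. Let $n\to\infty$.
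\end{proof}

\begin{prop}\label{p.circle}
If $\dim E^c=1$, then $f$ is weakly coherent on $M$.
\end{prop}
\begin{proof}[Proof of Proposition~\ref{p.circle}]
Let $x$ be tame and let $y$ be at stable distance at most $r$ from $x$. Let $\sigma$ be an embedded center arc of length at most $r$ starting at $x$. The length of $f^n\sigma$ is at most $v(f^nx)$, which is bounded, while $d(f^nx,f^ny)\to0$. So for large $n$ the path $f^n\sigma$ is $r$-close to a center path starting at $f^ny$. By Lemma~\ref{l.return}, with $x$ and $y$ exchanged, a neighborhood of $x$ in $L(x)$ lies in $\Wcs(y)$. Its projection to $P(y)$ along stable disks is continuous and injective, so the image is a neighborhood of $y$ in $L(y)$. This neighborhood lies in $\Wcs(x)$. The unstable direction is symmetric.
\end{proof}

\subsection{Minimal repellers.}
By Zorn's lemma there exist $cs$-sets which are minimal for inclusion.
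\begin{prop}\label{p.minimal}
Let $R$ be a minimal $cs$-set. Then $f$ is weakly coherent on $R$, and consequently $v$ is bounded on $R$.
\end{prop}
\begin{proof}[Proof of Proposition~\ref{p.minimal}]
The set $G=R\setminus B(R)$ is saturated, and it is open and dense in $R$. Fix $x_0\in G$. Let $R'$ be the set of $z\in R$ for which there are $z_k\to z$ in $R$ and $n_k\to\infty$ with $d(f^{n_k}z_k,L(x_0))\to0$. This set is closed and invariant, and it contains the $\alpha$-limit set of $x_0$. If $z\in R'$, every point of $W^s(z)$ is a limit of points at bounded stable distance from $z_k$, so $W^s(z)\subset R'$. Furthermore $v(f^{n_k}z_k)$ is bounded, because $L(x_0)\subset G$. By Lemma~\ref{l.epstein}, the distance to $L(x_0)$ tends to zero uniformly on $f^{n_k}L(z_k)$, so $L(z)\subset R'$. Thus $R'$ is a $cs$-set, and $R'=R$.

It follows that for any two non-empty open saturated subsets $V,V'$ of $R$ there are arbitrarily large $n$ with $f^nV\cap V'\ne\emptyset$. Let $V$ be the saturation of a small neighborhood of $x_0$ in $R$. By Lemma~\ref{l.epstein} we may assume $\overline V\subset G$. For each $N$ the open saturated sets $\bigcup_{n\ge N}f^{-n}V$ and $\bigcup_{n\ge N}f^nV$ meet every non-empty open saturated subset of $R$, so they are dense. By Baire's theorem, there is a dense set of points $x\in R$ which visit $V$ at arbitrarily large positive and negative times.

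Let $x$ be such a point and let $y\in R$ be at stable distance at most $r$ from it. Along the positive visiting times, both $v(f^nx)$ and $v(f^ny)$ are bounded. So $(f^ny,f^nx)$ is $r$-parallel for infinitely many $n$. By Lemma~\ref{l.return}, the center ball of radius $r$ around $y$ lies in $\Wcs(x)$. Symmetrically, if $y\in R$ is at unstable distance at most $r$ from $x$, then this ball lies in $\Wcu(x)$.

These inclusions pass to limits. Let $x,y\in R$ be arbitrary points at stable or unstable distance at most $r/2$, and choose $x'\to x$ in the dense set above. In the stable case choose $y'\in\Ws(x')$ with $y'\to y$. In the unstable case take $y'=\Wu(x')\cap\Wcs(y)$. In both cases $y'\in R$ and $y'\to y$. Hence $f$ is weakly coherent on $R$, and Theorem~\ref{t.criterion} applies.
\end{proof}

The next lemma expresses that a proper $cs$-set $R$ is a repeller. Let $\Delta(z)\in[0,\infty]$ be the distance from $z$ to $R$ inside $W^u(z)$.
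\begin{lemma}\label{l.repeller}
Let $R\ne M$ be a $cs$-set. Then some point of $M$ is not chain recurrent, and $f$ is not centrally transitive. Moreover, for every $z\notin R$ the leaf $W^s(z)$ contains a point where $\Delta=\infty$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l.repeller}]
An unstable leaf passing close to $x\in R$ crosses $\Wcs(x)\subset R$. Therefore the sets $\{\Delta<t\}$ are open. The sets $\{\Delta\le t\}$ are compact. We also have $\Delta\ge d(\cdot,R)$ and $\Delta\circ f\ge\lambda^{-1}\Delta$. For small $t$, the set $U=\{\Delta<t\}$ is neither empty nor $M$, and $f^{-1}(\overline U)\subset U$. As $M$ is connected, the boundary of $U$ is non-empty, and its points are not chain recurrent.

A center leaf in $R$ does not have a dense orbit. Any other center leaf $L$ is a compact set disjoint from $R$, so $\inf_{f^nL}\Delta\to\infty$. Only finitely many forward iterates of $L$ meet $U$, so its forward orbit is not dense either. Moreover, $\Delta=\infty$ at all accumulation points of the sequence $f^nL$.

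Let $z\notin R$ and suppose $f^{n_k}z\to w$. Every point of $L(w)$ is a limit of points of $f^{n_k}L(z)$. Hence $\Delta=\infty$ on $L(w)$, and therefore on $\Wcu(w)$. This disk meets $W^s(f^{n_k}z)$ for large $k$, and the set $\{\Delta=\infty\}$ is invariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}(2)]
By Lemma~\ref{l.repeller}, $M$ is a minimal $cs$-set. Apply Proposition~\ref{p.minimal}.
\end{proof}

\section{One-dimensional unstable bundle}\label{s.codim}

\begin{prop}\label{p.codim}
If $E^u$ is one-dimensional and orientable, then $M$ is a minimal $cs$-set.
\end{prop}

\subsection{Proof of Proposition~\ref{p.codim}.}
Suppose that $R\ne M$ is a minimal $cs$-set. We shall find a stable leaf outside $R$ on which $\Delta$ is finite, in contradiction to Lemma~\ref{l.repeller}.

Let $\varphi_t$ be the continuous flow of unit speed along the unstable leaves. By Proposition~\ref{p.minimal}, $v$ is bounded on $R$ and $f$ is weakly coherent on $R$. By Lemma~\ref{l.persist}, the disks $\Wcs(x)$, $x\in R$, define a codimension one lamination of $R$ transverse to $\varphi$. We call its local leaves \emph{sheets}. In a flow box they are pairwise disjoint continuous graphs over one another.

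The set $R$ is not open, so it is not invariant under $\varphi$. After reversing the flow if necessary, there is $p\in R$ with $\varphi_t(p)\notin R$ for all small $t>0$. Let $S$ be the leaf of the lamination through $p$, with its manifold topology. For $x\in S$ put
$$\tau(x)=\min\big\{2r,\ \inf\{t>0:\varphi_t(x)\in R\}\big\}.$$
By the description of $R$ in flow boxes, $\tau$ is continuous and its zero set is open and closed. So $\tau>0$ on $S$.

\begin{lemma}\label{l.core}
The set $\{\tau\ge r\}$ is compact in $S$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l.core}]
Let $\tau(x_k)\ge r$. We may assume that $x_k$ converges in $M$ to a point $x\in R$. The sheet of $x_k$ passes through $\varphi_{t_k}(x)$, with $t_k\to0$. If $t_k<t_l$ for large $k$ and $l$, then the sheet of $x_l$ contains $\varphi_t(x_k)$ for some $0<t<r$, which is impossible. So $t_k=0$ for large $k$. Hence $x\in S$ and $x_k\to x$ in $S$.
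\end{proof}

\begin{lemma}\label{l.product}
There are a compact manifold $\hat L$ and a finite covering $\Theta:\hat L\times W^s(p)\to S$ which maps each $\hat L\times\{y\}$ onto $L(y)$ and each $\{c\}\times W^s(p)$ onto a stable leaf.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{l.product}]
Let $\gamma$ be a center path and $\beta$ a stable path with the same starting point in $S$. They are two sides of a rectangle $[0,1]^2\to S$ whose horizontal paths lie in center leaves and whose vertical paths lie in stable leaves. To see this, apply $f^n$ so that $f^n\beta$ is very small. By Lemma~\ref{l.epstein}, the lifts of $f^n\gamma$ to the points of $f^n\beta$ stay near $f^n\gamma$. By Lemma~\ref{l.persist} they lie in $\Wcs(f^n\gamma(t))$ and can be moved along plaques into $\Ws(f^n\gamma(t))$. Now apply $f^{-n}$.

The rectangle is unique, and its fourth corner depends only on the homotopy classes of $\gamma$ and $\beta$ in their leaves. Stable leaves are simply connected. So the fourth corner defines a local homeomorphism $\Theta:\tilde L\times W^s(p)\to S$, where $\tilde L$ is the universal cover of $L(p)$. Reversing $\gamma$ shows that $\Theta$ maps each $\{c\}\times W^s(p)$ bijectively onto a stable leaf. Reversing $\beta$ shows that $\tilde L\times\{y\}$ covers $L(y)$. Hence every small product neighborhood in $S$ is evenly covered, and $\Theta$ is a covering.

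The rectangles over loops define an action of $\pi(p)$ on $W^s(p)$. The orbit of $y$ lies in $L(y)\cap W^s(p)$, whose cardinality is bounded by \eqref{e.count}. So a subgroup of finite index acts trivially, and $\Theta$ descends to $\hat L\times W^s(p)$, where $\hat L$ is the corresponding finite cover of $L(p)$. The fiber over $p$ is closed and discrete and lies in the compact set $\hat L\times(L(p)\cap W^s(p))$. Hence it is finite.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.codim}]
Identify $W^s(p)$ with $\mathbb R^{d_s}$, where $d_s=\dim E^s$, and write $\tau$ also for $\tau\circ\Theta$. By Lemmata~\ref{l.core} and~\ref{l.product} there is a closed ball $\mathbb B\subset\mathbb R^{d_s}$ centered at $0$ such that $\tau<r$ outside $\hat L\times\mathbb B$. Consider the local homeomorphism
$$\Psi:\hat L\times\mathbb R^{d_s}\times(-2r,2r)\to M,\qquad\Psi(c,y,t)=\varphi_t(\Theta(c,y)).$$
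Let $\mathcal G$ be the pullback of the stable foliation, and let $\pr(c,y,t)=y$. Locally, $\Psi$ maps each fiber of $\pr$ onto an open subset of a disk $\Wcu(x)$, and these disks are transverse to the stable leaves. So $\mathcal G$ is topologically transverse to the fibers of $\pr$. A path in $\mathbb R^{d_s}$ therefore lifts to the leaf of $\mathcal G$ through a given point, uniquely and continuously in the data, as long as the lift stays in a compact set.

The sets $\{c\}\times\mathbb R^{d_s}\times\{0\}$ are leaves of $\mathcal G$. Fix $c\in\hat L$, and choose $0<t_0<\tau(c,0)$ so small that all radii of $\mathbb B$ lift from $(c,0,t_0)$ to paths on which $|t|<r$. The point $z=\Psi(c,0,t_0)$ is not in $R$, so $W^s(z)$ is disjoint from $R$. Since $\Psi$ maps $\{t=0\}$ and $\{t=\tau\}$ into $R$, we have $0<t<\tau$ along every lift starting at $(c,0,t_0)$. Outside $\mathbb B$ this gives $t<r$. Hence every ray from the origin lifts entirely, with $0<t<r$.

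These lifts form the image of a continuous section of $\pr$ over $\mathbb R^{d_s}$. The image is open and closed in the leaf of $\mathcal G$ through $(c,0,t_0)$, so it is this whole leaf. As $\Theta$ is a covering, $\Psi$ has inverse branches defined on balls of uniform radius at all points with $|t|\le r$. Therefore every stable path starting at $z$ lifts to this leaf, and $\Psi$ maps the leaf onto $W^s(z)$. It follows that $\Delta<r$ on $W^s(z)$. This contradicts Lemma~\ref{l.repeller}.
\end{proof}

\subsection{Conclusion.}
\begin{proof}[Proof of Theorem~\ref{t.main}(3)]
If $\dim E^c=1$, apply Proposition~\ref{p.circle} and Theorem~\ref{t.criterion}. Let $\dim E^u=1$. If $E^u$ is not orientable, lift $f$ and $\Fc$ to its orientation cover. The lifted leaves are compact, and a bound for their volumes is a bound for $v$. So we may assume that $E^u$ is orientable. Then Propositions~\ref{p.codim} and~\ref{p.minimal} show that $v$ is bounded. If $\dim E^s=1$, consider $f^{-1}$.
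\end{proof}

Theorem~\ref{t.torus} follows from Theorem~\ref{t.main}(3) and the classification in the uniformly compact case:
\begin{otherthm}[Bohnet \cite{B13}]
Let $f$ be a partially hyperbolic $C^1$-diffeomorphism of a closed connected manifold $M$ which preserves a uniformly compact center foliation $\Fc$ of codimension $q$, and let $E^u$ be one-dimensional and oriented. Then $\Fc$ has trivial holonomy, $M/\Fc$ is homeomorphic to $\mathbb T^q$, and the induced homeomorphism is topologically conjugate to a hyperbolic automorphism.
\end{otherthm}

\end{document}
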